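\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Fourier interpolation on the complex plane]{Fourier interpolation on the complex plane\\ and Kleinian groups}
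\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an interpolation formula that recovers a Schwartz function on $\C$ from its values and those of its Fourier transform at the square roots of the Gaussian integers. Uniqueness fails for every larger dilate of this set. For the square roots of two arbitrary lattices, we show that the threshold for Fourier uniqueness is the boundary of a deformation space of Kleinian groups. We also prove interpolation formulas, at the critical spacing, from the level sets of complex and of indefinite real quadratic forms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Radchenko and Viazovska \cite{RV} found Schwartz functions $a_n$ such that
\begin{equation}\label{eq:RV}
f(x)=\sum_{n\ge0}a_n(x)f(\sqrt n)+\sum_{n\ge0}\widehat{a_n}(x)\widehat f(\sqrt n)
\end{equation}
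for every even Schwartz function $f$ on $\R$. The spacing is critical, since uniqueness fails for the nodes $\pm\sqrt{\alpha n}$ when $\alpha>1$ \cite{KNS}. The generating series of the $a_n(x)$ is a modular integral for $\Gamma(2)$, a group that is free on two parabolic elements modulo $\pm1$. In $\R^d$ the same group gives formulas for radial functions \cite{BRS} and formulas whose nodes are entire spheres \cite{Sto}. For $d=3,4$, Radchenko and Sun \cite{RSun} obtain the modular integrals from Maass--Poincar\'e type series, by removing a non-holomorphic part with an automorphic correction.

Much less is known about discrete nodes in dimension $d\ge2$. Discrete uniqueness sets were constructed in \cite{RamSto,Via}. Adve \cite{Adve} found such sets whose spacing has the optimal order of magnitude, with a sufficiently small constant. In search of a direct analogue of \eqref{eq:RV}, Radchenko and Stoller \cite{RSto} considered coordinatewise square roots of lattices in $\R^d$, such as those coming from totally real fields. They proved that an interpolation formula forces an associated subgroup of $\mathrm{PSL}_2(\R)^d$ to be a free product, and that for $d\ge2$ this subgroup is never a discrete free product. They also suggested that discreteness should be necessary.

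In this paper we show that a direct analogue does exist in the plane, provided that the square roots are taken in $\C$. For $f\in\mS(\C)$ put
\[
\widehat f(\xi)=\int_\C f(w)e^{-2\pi i\re(w\xi)}\,dw,
\]
where $dw$ is Lebesgue measure. This is the Euclidean Fourier transform evaluated at $\bar\xi$. We call a family $(a_w)$ of Schwartz functions \emph{tempered} if each Schwartz seminorm of $a_w$ is bounded by a polynomial in $|w|$.

\begin{theorem}\label{thm:gauss}
Let $\alpha,\beta>0$.
\begin{itemize}
\item[(1)] If $\alpha\beta\le1$, then there are tempered families $(a_w)$, $(\widetilde a_w)$ such that
\[
f=\sum_{w^2\in\alpha\Z[i]}f(w)\,a_w+\sum_{w^2\in\beta\Z[i]}\widehat f(w)\,\widetilde a_w
\]
for every $f\in\mS(\C)$, with absolute convergence in $\mS(\C)$.
\item[(2)] If $\alpha\beta>1$, then the functions $f\in\mS(\C)$ for which all these values $f(w)$, $\widehat f(w)$ vanish form an infinite-dimensional space. Unless $\alpha\beta=\cos^{-2}(\pi\theta)$ with $\theta\in\Q$, the values can moreover be prescribed arbitrarily, subject only to rapid decay.
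\end{itemize}
\end{theorem}

This is a special case of two results on general lattices and quadratic forms. Let $(\F,V,Q)$ be one of
\begin{align*}
&\F=\C,\quad V=\C^n,\quad Q(v)=v_1^2+\dots+v_n^2 &&(n\ge1),\\
&\F=\R,\quad V=\R^p\times\R^q,\quad Q(x,y)=|x|^2-|y|^2 &&(p,q\ge1).
\end{align*}
Let $B$ be the symmetric $\F$-bilinear form with $B(v,v)=Q(v)$, and define the Fourier transform on $V$ by the kernel $e^{-2\pi i\re B(v,\xi)}$. For a lattice $\Lambda\subset\F$ set
\[
Z_\Lambda=\{v\in V: Q(v)\in\Lambda\},\qquad
\Lambda^\#=\{\ell\in\F:\re(\ell\lambda)\in2\Z\text{ for all }\lambda\in\Lambda\}.
\]
Given two lattices $\Lambda,M\subset\F$, let $\Gamma\subset\SL_2(\C)$ be the group generated by
\[
U=\left\{\begin{psmallmatrix}1&\ell\\0&1\end{psmallmatrix}:\ell\in\Lambda^\#\right\}
\quad\text{and}\quad
\widetilde U=\left\{\begin{psmallmatrix}1&0\\m&1\end{psmallmatrix}:m\in M^\#\right\}.
\]
We say that $\Gamma$ \emph{is a free product} if the natural map $U*\widetilde U\to\Gamma$ is an isomorphism. A tempered distribution is \emph{carried} by a set if it annihilates every Schwartz function that vanishes on this set.

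\begin{theorem}\label{thm:main}
Suppose that $\Gamma$ is discrete, geometrically finite, and a free product. Let $r\ge0$.
\begin{itemize}
\item[(1)] For every $\nu\in\mS'(V)$ there are $\mu,\widetilde\mu\in\mS'(V)$, carried by $Z_\Lambda\cap\{|v|>r\}$ and $Z_M\cap\{|v|>r\}$ respectively, such that
\[
\langle\nu,f\rangle=\langle\mu,f\rangle+\langle\widetilde\mu,\widehat f\rangle\qquad\text{for all }f\in\mS(V).
\]
\item[(2)] If $V=\C$, then there are tempered families $(a_w)$, $(\widetilde a_w)$ such that
\[
f=\sum_{w^2\in\Lambda,\ |w|>r}f(w)\,a_w+\sum_{w^2\in M,\ |w|>r}\widehat f(w)\,\widetilde a_w\qquad\text{for all }f\in\mS(\C).
\]
\end{itemize}
\end{theorem}

For the converse direction, let $\mathcal N$ be the space of all $f\in\mS(V)$ with $f|_{Z_\Lambda}=0$ and $\widehat f|_{Z_M}=0$. We call $(\Lambda,M)$ a \emph{uniqueness pair} if $\mathcal N=0$.

\begin{theorem}\label{thm:converse}
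\leavevmode
\begin{itemize}
\item[(1)] If $\Gamma$ is not a free product, then $\dim\mathcal N=\infty$.
\item[(2)] If $V=\C$ and $\Gamma$ is not discrete, then $\dim\mathcal N=\infty$. In this case every pair of rapidly decreasing functions on $Z_\Lambda$ and $Z_M$ is equal to $(f|_{Z_\Lambda},\widehat f|_{Z_M})$ for some $f\in\mS(\C)$.
\end{itemize}
\end{theorem}

Together with the density theorem for Kleinian groups, these results locate the threshold for all pairs of planar lattices.

\begin{corollary}\label{cor:closure}
For $V=\C$, the closure of the set of uniqueness pairs in the space of pairs of lattices is exactly the set of pairs for which $\Gamma$ is a discrete free product.
\end{corollary}

By Lemma~\ref{lem:pingpong} below, the hypotheses of Theorem~\ref{thm:main} hold whenever
\begin{equation}\label{eq:criterion}
|\ell m|\ge 2+2\left|\cos\arg(\ell m)\right|\qquad\text{for all nonzero }\ell\in\Lambda^\#,\ m\in M^\#.
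\end{equation}

\begin{remark}
The density of the nodes does not determine the outcome. Let $V=\C$, $\Lambda=\Z[i]$ and $M=\frac{11}{10}\Z[i]$. Then $\dim\mathcal N=\infty$ by Theorem~\ref{thm:gauss}. The pair $(\Lambda,e^{\pi i/4}M)$ satisfies \eqref{eq:criterion}, so rotating the second set of nodes by $\pi/8$ produces an interpolation formula.
\end{remark}

For $\F=\R$ we obtain the counterpart of Stoller's interpolation from spheres in all the remaining signatures.

\begin{corollary}\label{cor:hyp}
Let $p,q\ge1$ and $\alpha,\beta>0$. If $\alpha\beta\le1$, then every $f\in\mS(\R^p\times\R^q)$ is determined by its values on the quadrics $|x|^2-|y|^2\in\alpha\Z$ and the values of $\widehat f$ on the quadrics $|x|^2-|y|^2\in\beta\Z$, even after a bounded set of nodes is removed. This fails for a dense set of values $\alpha\beta>1$.
\end{corollary}

\subsection{Relation with earlier constructions}

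As in \cite{RV,Sto,RSun}, we translate the interpolation formula into a functional equation for a generating function. Here the generating function is harmonic on the upper half-space of $\R^3$, and the Fourier transform acts on it by a Kelvin transform. We first solve the functional equation without harmonicity and then make an automorphic correction, which means solving an elliptic equation on the quotient by $\Gamma$.

Gerbelli-Gauthier and Venkatesh \cite{GV} reproved \eqref{eq:RV} by a reduction of this kind, using cohomology with coefficients in the Weil representation. For convex cocompact groups, vanishing theorems of a similar nature are due to Bunke and Olbrich; see \cite{Olb}. In our setting the groups have cusps, the solutions must have moderate growth, and the coefficients may be infinite-dimensional. We deal with this by continuing across the domain of discontinuity, where Runge approximation in the manner of Malgrange \cite{Mal} applies, and by using a fundamental solution that decays rapidly in a half-space. The observation behind Theorem~\ref{thm:converse}(1), that a relation in $\Gamma$ obstructs interpolation, is due to Radchenko and Stoller \cite{RSto}.

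Section~\ref{sec:prelim} collects the facts we need about the Weil representation and Kleinian groups. Section~\ref{sec:gen} introduces the generating functions, and Section~\ref{sec:pde} solves the elliptic equation. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and the remaining statements in Section~\ref{sec:converse}. Section~\ref{sec:end} lists the cases that are left open.

\section{Preliminaries and notation}\label{sec:prelim}

We write $T^\ell=\begin{psmallmatrix}1&\ell\\0&1\end{psmallmatrix}$ and $S=\begin{psmallmatrix}0&-1\\1&0\end{psmallmatrix}$.

\subsection{Hyperbolic space and the operator \texorpdfstring{$D$}{D}}

We regard $\R^3$ as the set of quaternions $P=z+tj$ with $z\in\C$ and $t\in\R$, and we identify a quaternion $z+z'j$ with the matrix $\begin{psmallmatrix}z&iz'\\ i\bar z'&\bar z\end{psmallmatrix}$. An element $\gamma=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}\in\SL_2(\C)$ acts on $\R^3\cup\{\infty\}$ by
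\[
\gamma P=(aP+b)(cP+d)^{-1},\qquad t(\gamma P)=t(P)\,|cP+d|^{-2}.
\]
Let $\HH=\{t>0\}$, and let $\rho(P)$ be the hyperbolic distance from $j$ to $P\in\HH$. Then $2\cosh\rho(P)=(1+|P|^2)/t$, and $2\cosh\rho(\gamma j)=\|\gamma\|^2$ for the Hilbert--Schmidt norm. Define the $3\times3$ automorphy factor
\[
J(\gamma,P)=|cP+d|^{-1}\diag\big(1,(cP+d)^{-1}\big).
\]
It satisfies $J(\gamma\gamma',P)=J(\gamma',P)J(\gamma,\gamma'P)$, and on $\HH$ we have
\begin{equation}\label{eq:Jbound}
\|J(\gamma,P)\|\ll e^{\rho(P)+\rho(\gamma P)}.
\end{equation}

On functions $F=(F^0,F^1,F^2)^{\top}$ on $\R^3$ we consider the operator $D=\diag(\Delta,D_1)$, where $\Delta$ is the Euclidean Laplacian and
\[
D_1=\begin{pmatrix}2\partial_{\bar z}&i\partial_t\\ i\partial_t&2\partial_z\end{pmatrix},\qquad
\overline D_1=\begin{pmatrix}2\partial_z&-i\partial_t\\ -i\partial_t&2\partial_{\bar z}\end{pmatrix}.
\]
Since $D_1\overline D_1=\overline D_1D_1=\Delta$, any distribution annihilated by $D$ or by its transpose has harmonic components.

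The operator $D$ is conformally covariant: there is an invertible matrix $J'(\gamma,P)$, smooth for $P\ne\gamma^{-1}\infty$, such that
\begin{equation}\label{eq:cov}
D\big(J(\gamma,\cdot)\,F\circ\gamma\big)=J'(\gamma,\cdot)\,(DF)\circ\gamma .
\end{equation}
This classical fact is immediate for upper triangular $\gamma$, so it suffices to check it for $S$, where $J'(S,P)=|P|^{-5}\diag(1,P)$. The first entry is Kelvin's identity. For the second, write $D_1=\sum_e e\,\partial_e$ over an arbitrary orthonormal basis of $\R^3$, and use $D_1(|P|^{-1}P^{-1})=0$ and $d(-P^{-1})=P^{-1}\,dP\,P^{-1}$.

\subsection{The Weil representation}

Write $V=\C\times V'$, where the first coordinate is $w=v_1$ if $\F=\C$ and $w=x_1+iy_1$ if $\F=\R$. In both cases
\[
\re(\ell Q(v))=\re(\ell w^2)+\re(\ell Q(v'))\qquad(\ell\in\F),
\]
and the Fourier transform on $V$ is the product of those on $\C$ and $V'$. We have $\mS'(V')=\bigcup_kE_k$, where $E_k$ is the dual of the Hilbert space of functions $\phi$ with $x^a\partial^b\phi\in L^2(V')$ for $|a|+|b|\le k$. If $V=\C$, then $E_k=\C$.

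For a tempered distribution $\nu$ on $V$ or on $V'$, put
\[
\nu|T^\ell=e^{\pi i\re(\ell Q)}\nu\quad(\ell\in\F),\qquad \nu|S=\widehat\nu,
\]
and extend this to a right action of words in the symbols $T^\ell$ and $S^{\pm1}$. These operators are metaplectic \cite[Chapter~4]{Fol}. In particular, the operator of a word depends, up to a scalar of modulus one, only on its matrix $\gamma\in\SL_2(\F)$. Its norm on $E_k$ is $O(\|\gamma\|^k)$, because it is unitary on $L^2$ and conjugates the coordinates and partial derivatives into linear combinations of them with coefficients $O(\|\gamma\|)$.

The words $T^\ell$ and $S^{-1}T^mS$ define a genuine action of $U*\widetilde U$. For any other matrix that we use, we fix a word representing it. For a function or distribution $F$ on a subset of $\R^3$ with values in $E_k^3$, set
\[
(F|\gamma)(P)=J(\gamma,P)\big(F(\gamma P)|\gamma\big).
\]
Define $F|'\gamma$ in the same way with $J'$ in place of $J$. Then \eqref{eq:cov} reads $D(F|\gamma)=(DF)|'\gamma$.

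We say that $F$ has \emph{moderate growth} on a subset of $\HH$ if $\|F(P)\|_{E_k^3}\ll e^{N\rho(P)}$ there, for some $N$.

\begin{lemma}\label{lem:division}
If the matrix of a word $\gamma$ is parabolic, then $\nu\mapsto\nu|\gamma-\nu$ is surjective on $\mS'(V)$. For $V=\C$ this map has a continuous linear right inverse.
\end{lemma}

\begin{proof}
After a conjugation the matrix is $\pm T^\ell$ with $\ell\ne0$. The word $S^2$ acts by $v\mapsto-v$. Treating even and odd distributions separately, we therefore have to divide by $m(q)$, where $q=\re(\ell Q)$, $m(s)=\zeta e^{\pi is}-1$ and $|\zeta|=1$.

Let $s_n$ be the nonzero real zeros of $m$. Choose $0<\delta<\frac12\min(1,\min_n|s_n|)$ and a function $\chi\in C_c^\infty(-\delta,\delta)$ equal to $1$ near $0$. Put $\chi_0=\chi$ if $m(0)=0$, and $\chi_0=0$ otherwise. For $f\in\mS(V)$ define
\[
Af(v)=\frac1{m(q)}\Big((1-\chi_0(q))f(v)-\sum_n\chi(q-s_n)f\big(\sqrt{s_n/q}\;v\big)\Big),\qquad q=q(v).
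\]
On the support of $\chi(q-s_n)$ the number $\theta=\sqrt{s_n/q}$ lies in $[\frac12,2]$, and
\[
f(v)-f(\theta v)=(1-\theta)\int_0^1 v\cdot\nabla f\big((\theta+s(1-\theta))v\big)\,ds .
\]
Each derivative of $(1-\theta)/m(q)$ with respect to $q$ is bounded there, uniformly in $n$. Hence $A$ is continuous on $\mS(V)$. Moreover $A(m(q)f)=(1-\chi_0(q))f$.

By H\"ormander's division theorem \cite{Hor}, there is $\nu'\in\mS'(V)$ with $q\nu'=\nu$. Then
\[
m(q)\Big(A^{\top}\nu+\frac{q\chi_0(q)}{m(q)}\,\nu'\Big)=\nu .
\]
If $V=\C$, then $q=xy$ in suitable real linear coordinates. Division by $x$ on $\mS'(\C)$ is given by the transpose of $f\mapsto(f(x,y)-f(0,y)e^{-x^2})/x$, and similarly for $y$. So in this case $\nu'$ can be chosen continuously and linearly.
\end{proof}

\subsection{Kleinian groups}\label{sub:klein}

A discrete subgroup of $\SL_2(\C)$ is \emph{geometrically finite} if it has a Dirichlet domain with finitely many sides.

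\begin{lemma}\label{lem:pingpong}
If \eqref{eq:criterion} holds, then $\Gamma$ is discrete, geometrically finite, and a free product.
\end{lemma}

\begin{proof}
Let $H_\gamma\subset\HH$ be the open half-space of points closer to $\gamma j$ than to $j$. For $\gamma=T^\ell$ it lies over the half-plane $\re(z\bar\ell)>|\ell|^2/2$. For $\gamma=\begin{psmallmatrix}1&0\\m&1\end{psmallmatrix}$ it is the half-ball over the disc $|z-1/m|<1/|m|$. These two are disjoint exactly when $|\ell m|\ge2+2\cos\arg(\ell m)$.

Thus the unions $W$ and $\widetilde W$ of the $H_\gamma$ over $U\setminus\{1\}$ and $\widetilde U\setminus\{1\}$ are disjoint. The complements $\mathcal V$, $\widetilde{\mathcal V}$ of their closures are the open Dirichlet domains of $U$ and $\widetilde U$ at $j$, and they have finitely many sides. A nontrivial element of $U$ maps $\mathcal V$ into $W\subset\widetilde{\mathcal V}$, and symmetrically for $\widetilde U$. Hence every nonempty reduced word maps $\mathcal V\cap\widetilde{\mathcal V}$ into $W\cup\widetilde W$, which shows that $\Gamma$ is a discrete free product.

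The set $\mathcal V\cap\widetilde{\mathcal V}$ contains the open Dirichlet domain of $\Gamma$ and is disjoint from its own translates. It is therefore equal to this domain.
\end{proof}

From now until the end of Section~\ref{sec:main}, except in Section~\ref{sec:gen}, we assume the hypotheses of Theorem~\ref{thm:main}. In particular $\Gamma$ is torsion-free. Let $Y$ be the complement of its limit set in $\R^3\cup\{\infty\}$. Then $Y\subset\R^3$, and $\Gamma$ acts freely and properly discontinuously on $Y$. We use the following standard properties of geometrically finite groups \cite{BM,Mar,Bow}. The second is usually stated for $t\ge0$, and extends to $Y$ by reflection.
\begin{itemize}
\item[(K1)] The Dirichlet domain at $j$ is $\mathcal D=\{P:\rho(P)\le\rho(\phi P)\text{ for all }\phi\in\Sigma\}$ for a finite set $\Sigma\subset\Gamma$. Its closure meets the limit set only in parabolic fixed points.
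\item[(K2)] There are finitely many orbits of parabolic fixed points (cusps). Choose representatives $\fa=\sigma_\fa\infty$ with $\sigma_\fa\in\SL_2(\F)$, and let $\Gamma_\fa$ be their stabilizers. The group $\sigma_\fa^{-1}\Gamma_\fa\sigma_\fa$ acts by translations, cocompactly on a line or plane $\Pi_\fa\subset\C$. For all large $R$ the regions
\[
C_\fa(R)=\sigma_\fa\{P\in\R^3:\dist(P,\Pi_\fa)>R\},
\]
defined by the Euclidean distance, lie in $Y$. Their quotients $\Gamma_\fa\backslash C_\fa(R)$ embed disjointly in $\Gamma\backslash Y$, with compact complement.
\end{itemize}

\begin{lemma}\label{lem:cusps}
The set $Y$ is connected. The cusps $\infty$ and $0$ are inequivalent and have stabilizers $U$ and $\widetilde U$. All other cusps have cyclic stabilizers.
\end{lemma}

\begin{proof}
For the first claim it suffices to show that the limit set is not all of $\C\cup\{\infty\}$. This is clear for $\F=\R$. If it failed for $\F=\C$, then $\Gamma\backslash\HH$ would have finite volume. It would be the interior of a compact aspherical $3$-manifold bounded by tori, so its Euler characteristic would be $0$. But $\Z^2*\Z^2$ has Euler characteristic $-1$.

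Stabilizers of cusps are abelian. In a free product the factors are not conjugate, each factor contains the centralizers of its nontrivial elements, and an abelian subgroup that is not conjugate into a factor is cyclic. This gives the other claims.
\end{proof}

We take $\sigma_\infty=1$ and $\sigma_0=S^{-1}$.

\section{Generating functions and modular integrals}\label{sec:gen}

In this section the lattices $\Lambda$ and $M$ are arbitrary.

\subsection{Gaussians}

For $P=z+tj\in\HH$ let
\[
\bg_P(w)=(1,w,\bar w)^{\top}e^{\pi i\re(zw^2)-\pi t|w|^2}.
\]
Direct differentiation gives $D\bg_P(w)=0$ in the variable $P$. With $\mathbf w=(w,\bar w)^{\top}$ the exponent equals $\frac{\pi i}2\mathbf w^{\top}P\mathbf w$, and $\det P=|P|^2$. The formula for the Fourier transform of a Gaussian, and its first derivatives in $\xi$, therefore give
\begin{equation}\label{eq:FTg}
\widehat{\bg_P}=J(S,P)\,\bg_{SP}.
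\end{equation}

A distribution $\nu\in\mS'(V)$ is a continuous linear map $\mS(\C)\to E_k$ for some $k$. Its \emph{generating function} is
\[
F_\nu(P)=\langle\nu,\bg_P\rangle\in E_k^3 .
\]
For a function $F$ of polynomial growth in $z$, write $F(z+tj)=\int_\C\Phi_t(\lambda)e^{\pi i\re(z\lambda)}d\lambda$ in the sense of distributions. We say that $F$ has \emph{gap} $\kappa>0$ if $\Phi_t$ vanishes on $|\lambda|<\kappa$ for all large $t$.

\begin{lemma}\label{lem:gen}
\leavevmode
\begin{itemize}
\item[(1)] The map $\nu\mapsto F_\nu$ is injective. The function $F_\nu$ has moderate growth, $DF_\nu=0$, and $F_{\nu|\gamma}=F_\nu|\gamma$.
\item[(2)] $F_\nu$ extends to a distribution $F_\nu^+$ on $\R^3$, continuous and linear in $\nu$, such that $F^+_{\nu|\gamma}=F_\nu^+|\gamma$ away from $\gamma^{-1}\infty$.
\item[(3)] Suppose that $F\colon\HH\to E_k^3$ satisfies $DF=0$ and has moderate growth and gap $\kappa$. Then $F=F_\mu$ for some $\mu\in\mS'(V)$ supported in $|w|^2\ge\kappa$.
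\end{itemize}
\end{lemma}

\begin{proof}
(1) The derivatives of $\bg_P$ at $P=j$ span all polynomials times $e^{-\pi|w|^2}$. These are dense in $\mS(\C)$, which gives injectivity. Every Schwartz seminorm of $\bg_P$ has moderate growth. The transformation law is clear for $T^\ell$ and follows from \eqref{eq:FTg} for $S$.

(2) For $\varphi\in C_c^\infty(\R^3)$ the function $w\mapsto\int_\HH\varphi(P)\bg_P(w)\,dP$ is Schwartz, as one sees by integrating first in $z$. Let $\langle F_\nu^+,\varphi\rangle$ be the value of $\nu$ on this function. If $\nu\in\mS(V)$, then $F_\nu$ is bounded and $F_\nu^+$ is its extension by zero, so the transformation law holds. It follows in general by weak continuity.

(3) By interior estimates the derivatives of $F$ also have moderate growth. We have $\partial_t^2\Phi_t=\pi^2|\lambda|^2\Phi_t$. Hence $\Phi_t$ vanishes on $|\lambda|<\kappa$ for every $t>0$, and
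\[
\Phi_t=e^{-\pi|\lambda|t}\Phi+e^{\pi|\lambda|t}\Psi
\]
with distributions $\Phi,\Psi$ supported in $|\lambda|\ge\kappa$. Polynomial growth as $t\to\infty$ forces $\Psi=0$. Using $\Phi=e^{\pi|\lambda|t}\Phi_t$ with $t=2^{-n}$ on the annulus $|\lambda|\asymp2^n$, we see that $\Phi$ is tempered. The equation $D_1(F^1,F^2)^{\top}=0$ gives $\Phi^2=(\bar\lambda/|\lambda|)\Phi^1$.

For $f\in\mS(\C)$ and $w\ne0$ write $f(w)=f_0(w^2)+wf_1(w^2)$, and define
\[
\langle\mu,f\rangle=\langle\Phi^0,f_0\rangle+\langle\Phi^1,f_1\rangle\in E_k.
\]
This is a tempered distribution on $V$ with the required support. Since $\bar w/w=\bar\lambda/|\lambda|$ for $\lambda=w^2$, we get $F_\mu=F$.
\end{proof}

\subsection{The cocycle}

Fix $\nu\in\mS'(V)$. There is a unique family $c_\gamma\in\mS'(V)$, indexed by $\gamma\in U*\widetilde U$, such that
\[
c_{\gamma\gamma'}=c_\gamma|\gamma'+c_{\gamma'},\qquad c_\gamma=0\ \ (\gamma\in U),\qquad c_\gamma=\nu|\gamma-\nu\ \ (\gamma\in\widetilde U).
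\]
Let $h=s_1\cdots s_n$ be a reduced word, so that the letters $s_l$ lie alternately in $U\setminus\{1\}$ and $\widetilde U\setminus\{1\}$. With $h_l=s_l\cdots s_n$ and $h_{n+1}=1$ we have
\begin{equation}\label{eq:cocycle}
c_h=\sum_{l:\ s_l\in\widetilde U}\big(\nu|h_l-\nu|h_{l+1}\big).
\end{equation}
Each \emph{proper suffix} $h_2,\dots,h_n$ occurs exactly once in this sum.

A \emph{modular integral} for $\nu$ is a solution of $DF=0$ on $\HH$, of moderate growth, such that
\begin{equation}\label{eq:modint}
F|\gamma-F=F_{c_\gamma}\qquad\text{for all }\gamma\in U*\widetilde U.
\end{equation}

\begin{proposition}\label{prop:reduction}
Let $F$ be a modular integral for $\nu$, and define $\widetilde F$ by $F+\widetilde F|S=F_\nu$. If $F$ and $\widetilde F$ have gap $\kappa>r^2$, then $F=F_\mu$ and $\widetilde F=F_{\widetilde\mu}$ with $\mu,\widetilde\mu$ as in Theorem~\ref{thm:main}(1).
\end{proposition}

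\begin{proof}
Lemma~\ref{lem:gen} gives $\mu$ and $\widetilde\mu$, supported in $|w|^2\ge\kappa$, such that $\nu=\mu+\widetilde\mu|S$. By \eqref{eq:modint}, $F$ is invariant under $U$ and $F_\nu-F$ under $\widetilde U$. Thus $\mu|T^\ell=\mu$ for $\ell\in\Lambda^\#$, and $\widetilde\mu|T^m=\widetilde\mu$ for $m\in M^\#$.

Let $f\in\mS(V)$ vanish on $Z_\Lambda\cap\{|v|>r\}$. Near any point of $\supp\mu$ the map $Q\colon V\to\F$ is a submersion. By Taylor's formula we can write
\[
f=\sum_\ell\big(e^{\pi i\re(\ell Q)}-1\big)f_\ell
\]
near this point, where $\ell$ runs over a basis of $\Lambda^\#$ and the $f_\ell$ are smooth. Hence $f\mu=0$, and so $\langle\mu,f\rangle=0$. The same argument applies to $\widetilde\mu$.
\end{proof}

\section{The inhomogeneous equation}\label{sec:pde}

Fix $\kappa>0$. The Newton kernel decays too slowly to be summed over a cusp group, so we begin by replacing it.

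\begin{lemma}\label{lem:fund}
The operator $D$ has a block diagonal fundamental solution $\mathcal E$, smooth away from $0$, with the following properties.
\begin{itemize}
\item[(1)] $\mathcal E$ and its derivatives decay rapidly as $|P|\to\infty$ in every half-space $t\ge-t_0$.
\item[(2)] For $t>0$ the Fourier transform of $\mathcal E$ in $z$ vanishes on $|\lambda|<\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\eta\in C_c^\infty(\C)$ equal to $1$ on $|\lambda|\le\kappa$, and put
\[
e(\lambda,t)=\frac{\eta(\lambda)e^{-\pi|\lambda|t}-e^{-\pi|\lambda||t|}}{2\pi|\lambda|},\qquad
\mathcal E_0(z+tj)=\frac14\int_\C e(\lambda,t)e^{\pi i\re(z\lambda)}\,d\lambda .
\]
Then $(\partial_t^2-\pi^2|\lambda|^2)e=\delta(t)$, so $\Delta\mathcal E_0=\delta$. On $|\lambda|\le\kappa$ the function $e$ is zero for $t\ge0$ and equals $-\sinh(\pi|\lambda|t)/(\pi|\lambda|)$ for $t<0$. This proves (2) and shows that $e$ is smooth in $\lambda$. For $t\ge-t_0$ we have
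\[
|\partial_\lambda^ae(\lambda,t)|\ll_{a,t_0}(1+|\lambda|)^{-1-|a|}e^{-\kappa t}.
\]
Hence $\mathcal E_0\ll_N|z|^{-N}e^{-\kappa t}$ for all $N\ge2$. For $t\ge1$ a direct estimate also gives $\mathcal E_0\ll e^{-\kappa t}$. Interior estimates for harmonic functions give the decay of the derivatives. Now take $\mathcal E=\diag(\mathcal E_0,\overline D_1\mathcal E_0)$.
\end{proof}

Let $X=\Gamma\backslash Y$. Fix a large $R$. By (K2) we can cover $X$ by the images of the regions $C_\fa(R)$ and of finitely many small balls that are relatively compact in $Y$ and embed in $X$. Denote all these subsets of $Y$ by $C_\iota$. For a cusp region let $\Gamma_\iota$ and $\sigma_\iota$ be as in (K2), and for a ball let both be trivial.

Choose a smooth partition of unity $(\chi_\iota)$ on $X$ subordinate to this cover. Choose also smooth functions $\psi_\iota$, supported in the image of $C_\iota$ and equal to $1$ near $\supp\chi_\iota$. All these functions are locally constant outside a compact subset of $X$. We view them as $\Gamma$-invariant functions on $Y$.

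By a \emph{source} we mean an $E_k^3$-valued distribution $g$ on $Y$ that satisfies $g|'\gamma=g$ for all $\gamma\in\Gamma$ and has compact support modulo $\Gamma$.

\begin{proposition}\label{prop:solve}
For every source $g$ there is an $E_k^3$-valued distribution $u$ on $Y$ such that
\begin{itemize}
\item[(1)] $u|\gamma=u$ for all $\gamma\in\Gamma$, and $Du=g$ on $\HH$;
\item[(2)] for large $R'$ and every $\fa$, the restriction of $u|\sigma_\fa$ to $\HH\cap\sigma_\fa^{-1}C_\fa(R')$ is a function that is bounded by a polynomial in $|P|$ and has gap $\kappa$.
\end{itemize}
On sources supported over a fixed compact subset of $X$, the map $g\mapsto u$ is linear and continuous.
\end{proposition}

\begin{proof}
\emph{Step 1: a parametrix.} Let $g_\iota=(1_{C_\iota}\chi_\iota g)|'\sigma_\iota$, extended by zero to $\R^3$. If $C_\iota$ is a ball, then $g_\iota$ has compact support. If $C_\iota$ is a cusp region, then $g_\iota$ is the sum of the images of one compactly supported distribution under $\sigma_\iota^{-1}\Gamma_\iota\sigma_\iota$.

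The element of this group with matrix $\pm T^\ell$ acts by a horizontal translation, followed by a constant operator of norm $O((1+|\ell|)^k)$. This operator commutes with $\mathcal E$ and is the same for $|$ and $|'$. By Lemma~\ref{lem:fund}, the convolution $\mathcal E*g_\iota$ therefore converges, is invariant under $\sigma_\iota^{-1}\Gamma_\iota\sigma_\iota$, and has the properties in (2).

Define the locally finite sum
\[
\mathcal Pg=\sum_\iota\ \sum_{\gamma\in\Gamma_\iota\backslash\Gamma}\Big(1_{C_\iota}\psi_\iota\cdot\big((\mathcal E*g_\iota)|\sigma_\iota^{-1}\big)\Big)\Big|\gamma .
\]
Then $D\mathcal Pg=g+\mathcal Kg$, where $\mathcal Kg$ collects the terms with the commutators $[D,\psi_\iota]$. The coefficients of $[D,\psi_\iota]$ have compact support in $X$, disjoint from $\supp\chi_\iota$. Hence $\mathcal K$ maps sources continuously to smooth sources supported over a fixed compact set $X_1\subset X$.

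\emph{Step 2: Runge approximation.} Choose $\theta\in C_c^\infty(Y)$ such that $\sum_{\gamma\in\Gamma}\theta\circ\gamma=1$ over $X_1$. Since $Y$ is connected, there is a connected open set $O$, relatively compact in $Y$, that contains $\supp\theta$ and meets $\{t<0\}$. Put $O^+=O\cap\HH$.

The restrictions to $O^+$ of the functions $D\varphi$, $\varphi\in C_c^\infty(O)^3$, are dense in $L^2(O^+)^3$. Indeed, a function that annihilates them, extended by zero to $O$, has harmonic components and vanishes for $t<0$. It therefore vanishes identically.

The restriction map $H_0^1(O)\to L^2(O^+)$ is compact. We approximate it by a map of finite rank and then move the range into the dense subspace above. For every $\ep>0$ this gives a continuous operator $A_\ep\colon H_0^1(O)^3\to C_c^\infty(O)^3$ of finite rank such that
\begin{equation}\label{eq:runge}
\|\varphi-DA_\ep\varphi\|_{L^2(O^+)}\le\ep\|\varphi\|_{H^1(O)}.
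\end{equation}
Since $E_k$ is a Hilbert space, \eqref{eq:runge} also holds for $E_k^3$-valued $\varphi$.

\emph{Step 3: a Neumann series.} Put
\begin{align*}
\mathcal P_1g&=\mathcal Pg-\sum_{\gamma\in\Gamma}\big(A_\ep(\theta\mathcal Kg)\big)\big|\gamma,\\
\mathcal K_1g&=\sum_{\gamma\in\Gamma}\big(1_{O^+}(1-DA_\ep)(\theta\mathcal Kg)\big)\big|'\gamma .
\end{align*}
Since $\mathcal Kg=\sum_\gamma(\theta\mathcal Kg)|'\gamma$, we have $D\mathcal P_1g=g+\mathcal K_1g$ on $\HH$.

Let $\mathcal L$ be the Banach space of locally square integrable sources that vanish outside $\Gamma O$, with the norm of $L^2(O)$. The operator $\mathcal K_1$ maps every source into $\mathcal L$. Only finitely many translates of $O$ meet $O$, so \eqref{eq:runge} shows that the norm of $\mathcal K_1$ on $\mathcal L$ is $O(\ep)$. Fix $\ep$ so that this norm is less than $1$, and set
\[
g^*=g-(1+\mathcal K_1)^{-1}\mathcal K_1g,\qquad u=\mathcal P_1g^*.
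\]
Then $Du=g^*+\mathcal K_1g^*=g$ on $\HH$. Outside a compact subset of $X$ we have $u=\mathcal Pg^*$, so (2) follows from Step~1. All the operations used are linear and continuous.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix $\nu\in\mS'(V)$ and $\kappa>r^2$. Since $\Gamma$ is a free product, the cocycle $c_\gamma$ is defined on $\Gamma$. We construct a modular integral to which Proposition~\ref{prop:reduction} applies.

\subsection{Construction of the modular integral}

For each $\iota$ we choose $\nu_\iota\in\mS'(V)$ such that
\begin{equation}\label{eq:local}
\nu_\iota|\gamma-\nu_\iota=c_\gamma\qquad\text{for all }\gamma\in\Gamma_\iota .
\end{equation}
For the balls and for the cusp $\infty$ we take $\nu_\iota=0$, and for the cusp $0$ we take $\nu_\iota=\nu$. The remaining groups $\Gamma_\iota$ are cyclic by Lemma~\ref{lem:cusps}, and we apply Lemma~\ref{lem:division} to a generator. Fix $k$ so that $\nu$ and all the $\nu_\iota$ take values in $E_k$.

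Define a distribution $G_\iota$ on $\Gamma C_\iota$ by
\[
G_\iota=F^+_{\nu_\iota}|\gamma-F^+_{c_\gamma}\qquad\text{on }\gamma^{-1}C_\iota .
\]
By \eqref{eq:local} the right side depends only on the coset $\Gamma_\iota\gamma$. The cocycle relation gives $G_\iota|\gamma-G_\iota=F^+_{c_\gamma}$ for all $\gamma\in\Gamma$. Put
\[
G=\sum_\iota\chi_\iota G_\iota,\qquad g=\sum_\iota[D,\chi_\iota]\,G_\iota .
\]
Then $G|\gamma-G=F^+_{c_\gamma}$ on $Y$, and $DG=g$ on $\HH$. Since $\sum_\iota[D,\chi_\iota]=0$, we have $g|'\gamma=g$. The commutators have compact support in $X$, so $g$ is a source.

Let $u$ be given by Proposition~\ref{prop:solve}, and let $F$ be the restriction of $G-u$ to $\HH$. Then $DF=0$, so $F$ is smooth, and \eqref{eq:modint} holds. For large $R'$ we have
\begin{equation}\label{eq:atcusp}
F=F_{\nu_\fa}-u\qquad\text{on }\HH\cap C_\fa(R').
\end{equation}
In particular, for large $t$ we have $F=-u$ and $\widetilde F=(F_\nu-F)|S^{-1}=u|\sigma_0$. Thus $F$ and $\widetilde F$ have gap $\kappa$.

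\subsection{Growth of the modular integral}

\begin{lemma}\label{lem:growth}
The function $F$ has moderate growth on $\HH$.
\end{lemma}

\begin{proof}
We first prove this on $\mathcal D$. By compactness it suffices to work near a point $x$ of the closure of $\mathcal D$ in $\R^3\cup\{\infty\}$, and we may assume that $x\notin\HH$.

Suppose that $x\in Y$. Near $x$ the function $F$ is the restriction of the distribution $G-u$, which has finite order there. By the mean value property, $F(P)$ is the value of this distribution on a radial bump function of integral one, centre $P$ and radius $t/2$. Hence $\|F(P)\|\ll t^{-N}$ near $x$, for some $N$.

Otherwise $x=\gamma\fa$ for some $\gamma\in\Gamma$ and some cusp $\fa$, by (K1). The domain $(\gamma\sigma_\fa)^{-1}\mathcal D$ lies in a Dirichlet domain of the translation group $\sigma_\fa^{-1}\Gamma_\fa\sigma_\fa$, so its projection to $\Pi_\fa$ is bounded. The points of $\mathcal D$ close to $x$ therefore lie in $\gamma C_\fa(R')$. There $F$ has moderate growth by \eqref{eq:atcusp}, Proposition~\ref{prop:solve}(2) and \eqref{eq:modint}.

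Now let $P\in\HH$ be arbitrary. By (K1) and discreteness there are elements $\gamma_0=1$ and $\gamma_l=\phi_l\gamma_{l-1}$, with $\phi_l\in\Sigma$ and $1\le l\le n$, such that $\rho(\gamma_lP)$ is strictly decreasing and $\gamma_nP\in\mathcal D$. The $\gamma_l$ are distinct and satisfy $\rho(\gamma_lj)\le2\rho(P)$. Hence $\|\gamma_l\|\ll e^{\rho(P)}$, and a comparison of volumes gives $n\ll e^{4\rho(P)}$. By \eqref{eq:modint},
\[
F(P)=(F|\gamma_n)(P)-\sum_{l=1}^n\big(F_{c_{\phi_l}}|\gamma_{l-1}\big)(P).
\]
The set $\Sigma$ is finite and $\rho(\gamma_lP)\le\rho(P)$. By \eqref{eq:Jbound} and the bound $O(\|\gamma_l\|^k)$ for the action on $E_k$, every term is $O(e^{N\rho(P)})$ for a fixed $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Lemma~\ref{lem:growth} and Proposition~\ref{prop:reduction}.

For part (2) let $V=\C$. The distance from a node $w$ to the other nodes of the same set is $\gg(1+|w|)^{-1}$. Therefore $\mu=\sum_wa_w(\nu)\delta_w$ and $\widetilde\mu=\sum_w\widetilde a_w(\nu)\delta_w$, with masses of polynomial growth.

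By Lemma~\ref{lem:division}, Lemma~\ref{lem:gen}(2) and Proposition~\ref{prop:solve}, the map $\nu\mapsto F$ is linear and continuous into the distributions on $\HH$. The Fourier coefficients of $F^0$ and $F^1$ at $\lambda=w^2$ are
\[
\big(a_w(\nu)+a_{-w}(\nu)\big)e^{-\pi t|w|^2}\quad\text{and}\quad w\big(a_w(\nu)-a_{-w}(\nu)\big)e^{-\pi t|w|^2}.
\]
So $a_w(\nu)$ is a continuous linear functional of $\nu$. By reflexivity, $a_w(\nu)=\langle\nu,a_w\rangle$ for some $a_w\in\mS(\C)$.

Fix one of the Hilbert norms that define the topology of $\mS(\C)$. The dual Hilbert space is the union over $N\ge1$ of the closed, convex, symmetric sets
\[
\{\nu:|\langle\nu,a_w\rangle|\le N(1+|w|)^N\text{ for all }w\}.
\]
By Baire's theorem one of them contains a ball about $0$. Thus the family $(a_w)$ is tempered, and the same holds for $(\widetilde a_w)$. The series in (2) therefore converges absolutely in $\mS(\C)$. Its sum has the same pairing as $f$ with every $\nu$, so it equals $f$.
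\end{proof}

\section{Proof of Theorem~\ref{thm:converse} and Theorem~\ref{thm:gauss}}\label{sec:converse}

The lattices are again arbitrary. Since $\Gamma$ is countable, there is an infinite set $\Xi\subset\C$ of points in distinct $\Gamma$-orbits, none of which is fixed by an element of $\Gamma$ other than $\pm1$. In particular $\infty\notin\Gamma\Xi$. Fix a nonzero $\eta\in\mS'(V')$, with $\eta=1$ if $V=\C$. Let $\mathcal C$ be the infinite-dimensional span of the distributions
\[
\nu_x=e^{-\pi i\re(xw^2)}\otimes\eta,\qquad x\in\Xi .
\]
By \eqref{eq:FTg} we have $F_{\nu_x}=(|P-x|^{-1}\eta,0,0)^{\top}$. Hence, for a word $\gamma$ with matrix $\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}\in\Gamma$,
\begin{equation}\label{eq:pole}
F^0_{\nu_x|\gamma}(P)=\frac{\eta|\gamma}{|a-cx|\,|P-\gamma^{-1}x|}.
\end{equation}
To prove that $\dim\mathcal N=\infty$, it suffices to show that the annihilator $\mathcal N^\perp\subset\mS'(V)$ meets $\mathcal C$ only in $0$.

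\subsection{Groups with a relation}

\begin{proof}[Proof of Theorem~\ref{thm:converse}(1)]
Let $h=s_1\cdots s_n$ be a shortest nonempty reduced word with matrix $\pm1$. Then $n\ge2$. The word $h$ acts by a scalar, possibly composed with $v\mapsto-v$, so its action commutes with that of $U$.

If $\nu$ is $U$-invariant, then $c_h=\nu|h-\nu$. If $\nu$ is $\widetilde U$-invariant, then $c_h=0$. In both cases $c_h$ is $U$-invariant, and by \eqref{eq:cocycle} this is a weakly closed linear condition on $\nu$. The space $\mathcal N^\perp$ is the weakly closed span of the $U$-invariant distributions $\delta_v$, $v\in Z_\Lambda$, and the $\widetilde U$-invariant distributions $\widehat{\delta_v}$, $v\in Z_M$. Hence $c_h$ is $U$-invariant for every $\nu\in\mathcal N^\perp$.

Now let $\nu\in\mathcal C$, and suppose that $\nu_x$ occurs in $\nu$ with a nonzero coefficient. By \eqref{eq:cocycle} and \eqref{eq:pole}, $F^0_{c_h}$ is a finite sum of multiples of functions $|P-y|^{-1}$ with $y\in\C$. By the minimality of $h$, we have $h_2\ne\pm h_l$ as matrices for $l\ne2$, so the pole at $h_2^{-1}x$ does not cancel. Thus $F^0_{c_h}$ is nonzero and tends to zero at infinity. It cannot be periodic, and therefore $\nu\notin\mathcal N^\perp$.
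\end{proof}

\subsection{Non-discrete groups}

Let $V=\C$ and suppose that $\Gamma$ is not discrete. The Lie algebra of its closure is nonzero and is invariant under $U$ and $\widetilde U$. Since a lattice is Zariski dense in $\R^2$, this Lie algebra is invariant under all upper and lower unipotent matrices. As $\mathfrak{sl}_2(\C)$ is simple over $\R$, it follows that $\Gamma$ is dense in $\SL_2(\C)$.

For $F\colon\HH\to\C^3$ put
\[
[F](P)=t^{1/2}|F^0(P)|+t\,\big|(F^1(P),F^2(P))\big|,\qquad \|F\|_N=\sup_{P\in\HH}e^{-N\rho(P)}[F](P).
\]
Then $[F|\gamma](P)=[F](\gamma P)$. The next lemma is a version of Hecke's estimate for modular forms.

\begin{lemma}\label{lem:hecke}
Let $N>0$. Suppose that $F_1$ and $F_2$ are annihilated by $D$ on $\HH$ and are invariant under $U$ and $\widetilde U$ respectively. Then
\[
\|F_1\|_N+\|F_2\|_N\ll_{N,\Gamma}\|F_1+F_2\|_N .
\]
\end{lemma}

\begin{proof}
Let $F=F_1+F_2$. As in \eqref{eq:cocycle}, $F_1|\gamma-F_1$ is a finite signed sum of translates of $F$. Hence
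\begin{equation}\label{eq:diff}
\big\|F_1|\gamma-F_1\big\|_N\ll_\gamma\|F\|_N\qquad(\gamma\in\Gamma).
\end{equation}
Choose a finite set $\Sigma'\subset\Gamma$ such that every point of the sphere $\rho=2$ is within distance $1$ of some $\gamma^{-1}j$ with $\gamma\in\Sigma'$. If $\rho(P)\ge2$, then $\rho(\gamma P)\le\rho(P)-1$ for some $\gamma\in\Sigma'$, and \eqref{eq:diff} gives
\[
[F_1](P)\le[F_1](\gamma P)+O\big(e^{N\rho(P)}\|F\|_N\big).
\]
Iterating and summing a geometric series, we obtain
\begin{equation}\label{eq:apriori}
\|F_1\|_N\ll\|F\|_N+\max_{\rho\le2}\,[F_1].
\end{equation}

It remains to bound the maximum by $O(\|F\|_N)$. If this were impossible, there would be a sequence of pairs with maximum $1$ and $\|F\|_N\to0$. By \eqref{eq:apriori} and harmonicity, a subsequence of the $F_1$ converges locally uniformly to a nonzero function annihilated by $D$. By \eqref{eq:diff} the limit is invariant under $\Gamma$, and hence under $\SL_2(\C)$. Invariance under $-1$ forces its last two components to vanish. Invariance under upper triangular matrices forces the first to be a multiple of $t^{-1/2}$, which is not harmonic. This is a contradiction.
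\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}(2)]
Let $\mathcal Rf=(f|_{Z_\Lambda},\widehat f|_{Z_M})$, viewed as a map into the Fr\'echet space of rapidly decreasing data. Its transpose is $\mathcal R^{\top}(\mu,\widetilde\mu)=\mu+\widetilde\mu|S$, where $\mu$ and $\widetilde\mu$ are sums of point masses of polynomial growth on $Z_\Lambda$ and $Z_M$.

Suppose that $\nu=\mu+\widetilde\mu|S$ ranges over a bounded subset of $\mS'(\C)$. Then $\|F_\nu\|_N$ is bounded for some $N$. By Lemma~\ref{lem:hecke}, so are $\|F_\mu\|_N$ and $\|F_{\widetilde\mu}\|_N$. Taking Fourier coefficients at height $t=(1+|w|^2)^{-1}$, we find that the masses at $w$ are bounded by a fixed polynomial in $|w|$. Thus preimages of bounded sets under $\mathcal R^{\top}$ are bounded. For a map between Fr\'echet spaces this is equivalent to surjectivity \cite[26.1]{MV}. So $\mathcal R$ is surjective, and by the open mapping theorem $\mathcal N^\perp$ is the image of $\mathcal R^{\top}$.

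It remains to show that $\mathcal N^\perp\cap\mathcal C=0$. By part (1) we may assume that $\Gamma$ is a free product. Suppose that $\nu=\mu+\widetilde\mu|S$ lies in $\mathcal C$ and that $\nu_x$ occurs in it with coefficient $1$. Since $\|F_\nu\|_{1/2}<\infty$, Lemma~\ref{lem:hecke} gives $\|F_\mu\|_{1/2}<\infty$. We have $c_h=\mu|h-\mu$. So there is a constant $C$ such that
\[
|F^0_{c_h}(P)|\le C\,(1+|P|^2)^{1/2}/t\qquad\text{for all }h\in\Gamma\text{ with }\rho(hj)\le1 .
\]
Let $\gamma=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}$ be a proper suffix of such an $h$. Take $P=\gamma^{-1}x+tj$ and let $t\to0$. By \eqref{eq:cocycle} and \eqref{eq:pole} we obtain
\begin{equation}\label{eq:lower}
|a-cx|^2+|b-dx|^2\ge C^{-2}.
\end{equation}

We claim that every $\gamma\in\Gamma\setminus\{1\}$ is a proper suffix of such an $h$. By symmetry, suppose that the first letter of $\gamma$ lies in $U$. Choose elements $g_n\ne1$ of $\Gamma$ with $g_n\to1$, and fix three distinct nontrivial elements of $\widetilde U$. For each $n$ one of the three, say $s$, is neither the first letter of $g_n$ nor the inverse of its last letter. Then $s^{-1}g_ns$ begins and ends with a letter from $\widetilde U$. Hence $h=\gamma^{-1}s^{-1}g_ns\gamma$ has $\gamma$ as a proper suffix. Since $h\to1$ as $n\to\infty$, the claim follows.

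Thus \eqref{eq:lower} holds for all $\gamma\in\Gamma\setminus\{1\}$. This contradicts the density of $\Gamma$.
\end{proof}

\subsection{The remaining statements}

\begin{proof}[Proof of Theorem~\ref{thm:gauss} and Corollary~\ref{cor:hyp}]
Let $\mathcal O=\Z[i]$ or $\mathcal O=\Z$ according as $\F=\C$ or $\F=\R$. For $\Lambda=\alpha\mathcal O$ and $M=\beta\mathcal O$ we have $\Lambda^\#=\frac2\alpha\mathcal O$ and $M^\#=\frac2\beta\mathcal O$.

If $\alpha\beta\le1$, then $|\ell m|\ge4$ for all nonzero $\ell\in\Lambda^\#$, $m\in M^\#$. So \eqref{eq:criterion} holds and Theorem~\ref{thm:main} applies.

If $\alpha\beta>1$, write $\alpha\beta=\cos^{-2}(\pi\theta)$ with $0<\theta<\frac12$. The element $\begin{psmallmatrix}1&2/\alpha\\0&1\end{psmallmatrix}\begin{psmallmatrix}1&0\\-2/\beta&1\end{psmallmatrix}$ of $\Gamma$ has trace $-2\cos(2\pi\theta)$. For rational $\theta$ it has finite order, so $\Gamma$ is not a free product. For irrational $\theta$ it is elliptic of infinite order, so $\Gamma$ is not discrete. Theorem~\ref{thm:converse} now gives the remaining assertions.
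\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closure}]
Let $\mathcal T$ be the set of pairs for which $\Gamma$ is a discrete free product. It contains all uniqueness pairs by Theorem~\ref{thm:converse}. It is closed, because a limit of discrete faithful representations of a non-elementary Kleinian group is discrete and faithful \cite{Jor}.

By the density theorem \cite{NS,Ohs}, every discrete faithful representation of $\Z^2*\Z^2$ in $\mathrm{PSL}_2(\C)$ is a limit of discrete faithful representations with geometrically finite image. In each of these the two factors map to parabolic groups of rank two. After conjugating by elements that tend to $1$, we may assume that their fixed points are $\infty$ and $0$. Hence every pair in $\mathcal T$ is a limit of pairs to which Theorem~\ref{thm:main} applies.
\end{proof}

\section{Concluding remarks}\label{sec:end}

For $V=\C$, the only pairs of lattices that our theorems leave undecided are those for which $\Gamma$ is a discrete free product that is not geometrically finite. The quotient then has a degenerate end, and the parametrix of Section~\ref{sec:pde} is not available there. We do not know whether all such pairs are uniqueness pairs. For the other spaces $V$ we have also not treated non-discrete free products.

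Unlike \eqref{eq:RV}, our formulas have infinitely many linear relations among the data, since any bounded set of nodes can be omitted. The basis functions are therefore not unique, and our construction gives them no closed form. It would be interesting to find a distinguished choice in Theorem~\ref{thm:gauss} and to express it through a complex analogue of the real-variable Kloosterman sums of \cite{Sto,RSun}.

\end{document}
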